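# Plateau's Laws for 2-Varifolds with Square Integrable Mean Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Consider an integral 2-varifold in $\mathbb R^3$ with generalized mean curvature in $L^2$. We prove that near each point of density less than 2, its support is bi-Lipschitz homeomorphic to a plane, a triple junction or a tetrahedral cone, and its second fundamental form is square integrable up to the junctions. The bound 2 is sharp. This describes the local structure of all such varifolds with finite mass and Willmore energy below $8\pi$.*

**Contents.** 1. Introduction. 2. Basic properties. 3. Geometrical properties of $\Sigma$. 4. Weighted estimates of the second fundamental form. 5. Lipschitz estimates. 6. Miscellaneous.

## 1. Introduction

Let $V$ be an integral 2-varifold in an open set $U\subset\mathbb R^3$, with weight measure $\mu$ and support $\Sigma$. Throughout, $V$ has generalized mean curvature $H\in L^2_{loc}(\mu)$, so that
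$$\int \operatorname{div}_\Sigma X\,d\mu=-\int X\cdot H\,d\mu\qquad\forall X\in C_c^1(U,\mathbb R^3).\tag{1.1}$$
Write $\Theta(x,r)=\mu(B(x,r))/\pi r^2$ and $\Theta(x)=\lim_{r\to0}\Theta(x,r)$.

The $L^2$ norm of $H$ is scale invariant, and Allard's theorem [Al72] does not apply at this exponent. Near a point of density one, Zhou [Zh22] showed that $\Sigma$ is a bi-Hölder disk. Bi and Zhou [BZ22] then showed that it has a bi-Lipschitz conformal $W^{2,2}$ parameterization.

Only two other densities below 2 can occur. The density $3/2$ belongs to the cone $\mathbb Y$, made of three half-planes meeting at $120^\circ$. The density $\frac3\pi\arccos(-\frac13)\approx1.82$ belongs to the cone $\mathbb T$ over the edges of a regular tetrahedron. These are the two junctions in Plateau's laws for soap films.

Regularity at such junctions is due to Taylor [Ta76] for almost minimal sets, with a bi-Hölder version by David [Da09]. For varifolds, it is due to Simon [Si93b] in the stationary case and to Colombo, Edelen and Spolaor [CES22] for bounded $H$ near polyhedral cones. At the critical exponent, Rupp and Scharrer [RS24] described all varifolds with Willmore energy below $6\pi$; see also [BZ24]. They reach $8\pi$ under extra hypotheses, each of which rules out junctions. As far as we know, the structure of a junction under the sole assumption $H\in L^2$ has remained open.

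We settle this problem. Put $S=\{x\in\Sigma:\Theta(x)>1\}$. By [BZ22], $\Sigma\setminus S$ is locally a $W^{2,2}$ surface, and we denote its second fundamental form by $A$.

**Theorem 1.1.** *There is a constant $L$, and for every $\eta>0$ there is $\varepsilon>0$, with the following property. Suppose $U\supset\overline B_{1/\varepsilon}$ and*
$$1<\Theta(0)<2,\qquad \Theta(0,1/\varepsilon)\le\Theta(0)+\varepsilon,\qquad \int_{B_{1/\varepsilon}}|H|^2d\mu\le\varepsilon^2.\tag{1.2}$$
*Let $\mathbf C=\mathbb Y$ if $\Theta(0)=3/2$, and $\mathbf C=\mathbb T$ otherwise. Then there is a map $\Psi:\mathbf C\cap B_1\to\Sigma$ such that:*

1. *$\Psi(0)=0$, and the image of $\Psi$ contains $\Sigma\cap B_{1/L}$;*
2. *$L^{-1}|x-y|\le|\Psi(x)-\Psi(y)|\le L|x-y|$ for all $x,y\in\mathbf C\cap B_1$;*
3. *$\Psi^{-1}(S)=\operatorname{sing}\mathbf C\cap B_1$.*

*Moreover, $\int_{B_1\setminus S}|A|^2d\mu\le\eta$.*

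After rescaling, (1.2) holds at every point with $1<\Theta<2$. So the following statement needs no smallness or minimizing assumption.

**Corollary 1.2.** *Every point of $\Sigma$ with $\Theta<2$ has a neighborhood in $\Sigma$ that is bi-Lipschitz homeomorphic to a neighborhood of the origin in its tangent cone, which is a plane, $\mathbb Y$ or $\mathbb T$. On this neighborhood $A$ is square integrable.*

**Corollary 1.3.** *Let $U=\mathbb R^3$, $\mu(\mathbb R^3)<\infty$ and $\frac14\int|H|^2d\mu<8\pi$. Then $\Sigma$ is compact, Corollary 1.2 applies at all its points, $S$ is a finite union of bi-Lipschitz arcs, and $\int_{\Sigma\setminus S}|A|^2d\mu<\infty$.*

At density 2 these conclusions fail, and at a junction one cannot improve bi-Lipschitz to $C^1$. Section 6 explains both points and gives an application to Brakke flows. We treat only codimension one, and we do not claim that $L$ is close to 1.

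The theorem has a simple formal explanation. Along a smooth triple edge, the three conormals add up to zero, and so do the three geodesic curvatures. The edge then drops out of the Gauss–Bonnet formula, and $\int|H|^2$ controls $\int|A|^2$. Two difficulties prevent us from arguing in this way.

First, $S$ is not known to be rectifiable, so there is no boundary value problem to start from. Second, [BZ22] bounds $\int|A|^2$ by a small constant on each Whitney ball of $\Sigma\setminus S$. There are infinitely many such balls, and these bounds cannot be summed.

We overcome both with a weighted estimate, which uses the conformal charts of Bi and Zhou and resembles a step in their proof. In their work, flatness at all scales makes the conformal factor a Muckenhoupt $A_2$ weight before it is known to be bounded. A weighted estimate for the mean curvature equation then controls all second derivatives, and Wente's inequality gives the Lipschitz bound.

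Here the degenerating quantity is $d=\operatorname{dist}(\cdot,S)$, and flatness makes $d^{1/2}$ an $A_2$ weight on $\Sigma$. Weighted by $d^{1/4}$, the curvature of the Whitney balls is bounded a priori. This weak bound is already enough to linearize the mean curvature equation across the rough set $S$. The outcome is the weighted estimate (4.9), which can be summed.

The parity argument in Lemma 3.1 and the test functions in Proposition 4.3 go back to [Si93b]. Absorbing a weighted supremum after a blow-up is in the spirit of [Si97]. The use of moving frames in Section 5 follows [MŠ95], [Hé02] and [BZ22]; see also [To94].

Section 2 collects known results. Section 3 describes the geometry of $\Sigma$ at all scales. Section 4 proves the curvature bound, and Section 5 constructs $\Psi$. Section 6 contains the corollaries and examples.

We use the following notation.

- $B(x,r)$ is an open ball in $\mathbb R^3$, $B_r=B(0,r)$, and $D_r$ is an open disk in $\mathbb R^2=\mathbb C$.
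- $C,c$ are positive universal constants, and $\psi=\psi(\varepsilon)$ tends to $0$ with $\varepsilon$. They may change from line to line.
- A *model* is a plane or an isometric copy of $\mathbb Y$ or $\mathbb T$. The *faces* of a model $Z$ are the components of $Z\setminus\operatorname{sing}Z$. They are convex planar sets.
- Integrals and $L^p$ norms on $\Sigma$ are taken with respect to $\mu$, and $\nabla^\Sigma$ is the tangential gradient.

## 2. Basic properties

**Lemma 2.1** (Monotonicity; [Si93a], [KS04, Appendix]). *The density exists everywhere, is upper semicontinuous, and is at least 1 on $\Sigma$. If $\overline B(x,\rho)\subset U$, $0<\sigma\le\rho$ and $0<\delta\le1$, then*
$$\Theta(x,\sigma)\le(1+\delta)\Theta(x,\rho)+\frac C\delta\int_{B(x,\rho)}|H|^2.\tag{2.1}$$
*If $\overline B_\rho\subset U$, then*
$$\int_{B_\rho}\Big|\frac{x^\perp}{|x|^2}+\frac H4\Big|^2=\pi\big(\Theta(0,\rho)-\Theta(0)\big)+\frac1{16}\int_{B_\rho}|H|^2+\frac1{2\rho^2}\int_{B_\rho}x\cdot H.$$

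In particular, (1.2) implies
$$\int_{B_{1/\varepsilon}}g^2\le C\varepsilon,\qquad\text{where } g=|H|+\frac{|x^\perp|}{|x|^2}.\tag{2.2}$$

**Lemma 2.2** ([AA76], [He64]; see [RS24, Section 3]). *A nonzero stationary integral 2-cone in $\mathbb R^3$ with density less than 2 is a model with multiplicity one.*

Tangent cones of $V$ are stationary integral cones. Hence $S=\{\Theta\ge3/2\}$, and $S$ is closed in $U$.

**Theorem 2.3** ([BZ22, Theorem 1.1 and Section 6]). *Suppose $0\in\Sigma$, $U\supset\overline B_1$, $\Theta(0,1)\le1+\varepsilon$ and $\int_{B_1}|H|^2\le\varepsilon^2$, with $\varepsilon$ small. Then there is a conformal $(1+\psi)$-bi-Lipschitz map $f:D_1\to\Sigma$ whose image contains $\Sigma\cap B_{1-\psi}$. Its induced metric $e^{2w}|dz|^2$ satisfies $|w|\le\psi$, and $\|f-\iota\|_{W^{2,2}}\le\psi$ for a linear isometric embedding $\iota$. Moreover,*
$$\Delta f=e^{2w}H\circ f.\tag{2.3}$$

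We call $f$ and its rescalings *conformal charts*. In such a chart the unit normal $N$ is in $W^{1,2}$, with $A_{ij}=N\cdot\partial_{ij}f$ and $|A|=|\nabla^\Sigma N|$. Also $\|A\|_{L^2}\le\psi$ on the image.

Two sets are *$\tau$-close in $B(x,r)$* if each point of either set in this ball is within $\tau r$ of the other set.

**Theorem 2.4** ([DDT08, Theorem 1.1]). *For every $\alpha>0$ there is $\tau>0$ with the following property. Let $E\subset\mathbb R^3$ be compact with $0\in E$. Suppose that whenever $x\in E$ and $B(x,r)\subset B_2$, the set $E$ is $\tau$-close in $B(x,r)$ to a model containing $x$. Then there are a model $Z$ and a bi-Hölder embedding $h:B_{3/2}\to B_2$ such that $|h-\mathrm{id}|\le\alpha$ and $E\cap B_1\subset h(Z\cap B_{3/2})\subset E$.*

An integral varifold $V$ determines a flat chain $[V]$ modulo 2.

**Theorem 2.5** ([Wh09]). *Let integral varifolds $V_k$ converge to $V$ in an open set, with locally bounded first variations. If $\partial[V_k]=0$ for all $k$, then $\partial[V]=0$.*

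## 3. Geometrical properties of $\Sigma$

In Sections 3–5 we assume (1.2). All points and radii are understood to be bounded by some fixed number, and $\varepsilon$ is small depending on that number. Shrinking $V$ by a factor $\rho\ge1$ only replaces $\varepsilon$ by $\rho\varepsilon$ in (1.2). So the constants $C,c$ do not depend on the bound.

By (2.1), for $x\in\Sigma$,
$$\Theta(x)-C\varepsilon\le\Theta(x,r)\le\Theta(0)+\psi<2.\tag{3.1}$$
In particular $\mu=\mathcal H^2\llcorner\Sigma$ in the region considered, and $\mu(B(x,r))$ is comparable to $r^2$. Put $R=\Sigma\setminus S$ and $d=\operatorname{dist}(\cdot,S)$. Since $0\in S$, we have $d(x)\le|x|$.

A *blow-up sequence* consists of varifolds $V_k$ satisfying (1.2) with $\varepsilon_k\to0$, points $x_k\in\Sigma_k$, and radii $r_k>0$, with $|x_k|+r_k$ bounded. A tilde denotes the image under $x\mapsto(x-x_k)/r_k$. We pass to subsequences freely.

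**Lemma 3.1.** *Along a blow-up sequence, $\tilde V_k$ converges to a model $Z$ with multiplicity one. Locally in Hausdorff distance, $\tilde\Sigma_k\to Z$ and $\tilde S_k\to\operatorname{sing}Z$. If $x_k\in S_k$ and $r_k/|x_k|\to0$, then $Z$ is a rotation of $\mathbb Y$.*

*Proof.* By (3.1) and Allard's compactness theorem, $\tilde V_k$ converges to a stationary integral varifold $Z$, and the supports converge.

If $x_k=0$, then (3.1) shows that the density ratios of $Z$ at $0$ are constant. By Lemma 2.2, $Z$ is a rotation of $\mathbb Y$ or $\mathbb T$. If $|x_k|/r_k$ is bounded, we get a translate of such a cone.

Suppose $x_k\in S_k$ and $r_k/|x_k|\to0$. Rescaled about $0$ by $|x_k|$, the varifolds converge to a rotation of $\mathbb Y$ or $\mathbb T$. Away from its vertex this cone has density at most $3/2$. Hence $\limsup_k\Theta(x_k,s|x_k|)\le3/2$ for some $s>0$. By (2.1) and (3.1), all density ratios of $Z$ at $0$ equal $3/2$. So $Z$ is a rotation of $\mathbb Y$.

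Moving $x_k$ to a nearest point of $S_k$, we conclude that $Z$ is a singular model whenever $d(x_k)/r_k$ is bounded.

In that case, limit points of $\tilde S_k$ lie in $\operatorname{sing}Z$ by (3.1). Conversely, suppose a ball $B$ centered on $\operatorname{sing}Z$ misses $\tilde S_k$ for infinitely many $k$. By Theorem 2.3, $\tilde\Sigma_k\cap B$ is then a Lipschitz surface without boundary, so $\partial[\tilde V_k]=0$ in $B$. Theorem 2.5 gives $\partial[Z]=0$ in $B$. This is false along a triple edge. Thus $\tilde S_k\to\operatorname{sing}Z$.

Finally, suppose $d(x_k)/r_k\to\infty$. Apply what we have proved with the radii $d(x_k)$. The origin is a regular point of the resulting model, so $\Theta(x_k,s\,d(x_k))\to1$ for some $s>0$. By (2.1), $Z$ is a plane, and $\tilde S_k$ leaves every compact set. ∎

**Lemma 3.2.** *In Lemma 3.1, for every large $\rho$ and all large $k$, there is a homeomorphism $h_k$ from $Z\cap B_\rho$ onto an open subset of $\tilde\Sigma_k$ containing $\tilde\Sigma_k\cap B_{\rho-1}$. It satisfies $h_k^{-1}(\tilde S_k)=\operatorname{sing}Z\cap B_\rho$, and $h_k\to\mathrm{id}$ uniformly.*

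*Proof.* By Lemma 3.1, for small $\varepsilon$ the set $\Sigma$ is $\psi$-close to a model at every point and scale considered. Take $\rho$ so large that $B_{\rho/2}$ contains a cone point of $Z$. Apply Theorem 2.4 to $\tilde\Sigma_k$ in $B_{8\rho}$, with $\alpha\to0$. The models obtained converge to $Z$ in $B_{3\rho}$. So in $B_{2\rho}$ they coincide with images of $Z$ under isometries tending to the identity. Composing gives $h_k$.

Points of $R$ are manifold points by Theorem 2.3. At a point of $S$ the tangent cones are singular, and Theorem 2.4 at small scales produces non-manifold points arbitrarily close to it. So $S$ is exactly the set of non-manifold points, which determines $h_k^{-1}(\tilde S_k)$. ∎

Apply this with $x_k=0$ and $r_k=1$, and use a diagonal argument. After a rotation, we obtain $\Lambda=\Lambda(\varepsilon)\to\infty$ and a homeomorphism
$$h:\mathbf C\cap B_\Lambda\to h(\mathbf C\cap B_\Lambda)\supset\Sigma\cap B_{\Lambda-1},\qquad|h-\mathrm{id}|\le\psi,$$
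which matches the singular sets.

We may assume $h(0)=0$. For $\mathbb Y$, translate along the spine. For $\mathbb T$, Theorem 2.4 produces topological tetrahedral points arbitrarily close to $0$, and $h(0)$ is the only one.

The *faces* of $\Sigma$ are the sets $F=h(K\cap B_\Lambda)$, where $K$ is a face of $\mathbf C$. Its *edges* are the images of the two or four rays of $\operatorname{sing}\mathbf C$. We write $\partial F=\overline F\cap S$. Each face is a topological disk, so we may fix a unit normal $N$ on it.

**Lemma 3.3.** *The maps $h_k$ send distinct faces of $Z$ into distinct faces of $\tilde\Sigma_k$. Hence each rescaled face either leaves every compact set or converges to the closure of a single face of $Z$.*

*Proof.* The image of a face of $Z\cap B_\rho$ is connected and misses $\tilde S_k$, so it lies in one face. Suppose $Z$ is singular, with $m\in\{3,6\}$ faces, and let $p$ be a cone point of $Z$. The number $m$ is determined by the local topology at $h_k(p)$. By the global homeomorphism $h$, this point lies in the closure of exactly $m$ faces. All of them must occur among the $m$ images. ∎

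Fix $\kappa\in(0,1/100)$ such that $Z\cap B(y,20\kappa)$ is a flat disk whenever $Z$ is a singular model and $y\in Z$ has distance 1 from $\operatorname{sing}Z$. For $y\in R$, define the *Whitney ball* and its curvature by
$$B_y=B(y,\kappa d(y)),\qquad a(y)=\|A\|_{L^2(B_y)}.$$
By Lemma 3.1, Theorem 2.3 applies in $10B_y$ with a constant tending to zero with $\varepsilon$. Thus $\Sigma\cap9B_y$ lies in one face, and
$$a(y)\le\psi,\qquad \|A\|_{L^2(5B_y)}\le C\sup_{y'\in\Sigma\cap5B_y}a(y').\tag{3.2}$$
The second bound follows by covering $\Sigma\cap5B_y$ with boundedly many Whitney balls.

A *chain* is a sequence $y_0,\dots,y_m\in R$ with $y_{i+1}\in B_{y_i}$.

**Lemma 3.4.** *Let $F$ be a face.*

1. *For $y\in F$, there is $y^+\in F$ with $d(y^+)\ge2d(y)$ and $|y^+-y|\le Cd(y)$. Also $\operatorname{dist}(y,\partial F)\le Cd(y)$.*
2. *Let $x,x'\in F$ and $t=|x-x'|\ge\kappa d(x)$. There is a chain in $F\cap B(x,Ct)$ from $x$ to $x'$ with $c\min\{d(x),d(x')\}\le d(y_i)\le Ct$. For each $s>0$, at most $C$ indices satisfy $s\le d(y_i)\le2s$.*
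3. *Any $z,z'\in S$ are joined by an arc in $S$ of diameter at most $C|z-z'|$.*

*Proof.* If (1) or (3) failed with $C=k$ and $\varepsilon_k\to0$, we would blow up at $y$ with radius $d(y)$, or at $z$ with radius $|z-z'|$. The required points and arcs exist in the limit model. Lemmas 3.1–3.3 transfer them back, a contradiction.

In the same way, for each $M$ there is $m(M)$ such that any $y,y'\in F$ with $|y-y'|\le M\min\{d(y),d(y')\}$ are joined by a chain of at most $m(M)$ points. Indeed, after blowing up at $y$ with radius $d(y)$, both limit points lie in one face of $Z$. The segment between them is a compact subset of that face, and we approximate a fine partition of it by points of $\tilde F_k$.

For (2), follow $x,x^+,x^{++},\dots$ until $d\ge t$, and do the same from $x'$. Along these sequences $d$ grows geometrically, so the total displacement is at most $Ct$. Join consecutive points, and the two final points, by chains of bounded length. Along each such chain, $d$ changes by a bounded factor. ∎

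The next lemma shows that $d^{1/2}$ is an $A_2$ weight.

**Lemma 3.5.** *We have $\mu(S)=0$ in the region considered. If $r\ge d(x)$ and $0<s\le2r$, then*
$$\int_{B(x,r)\cap\{d\le s\}}d^{-1/2}\le Cr^{3/2}(s/r)^{3/8}.\tag{3.3}$$
*In particular, $\int_{B(x,r)}d^{-1/2}\le Cr^{3/2}$.*

*Proof.* The singular set of a model consists of at most four rays. Fix a small $\tau$. By Lemma 3.1, for $z\in S$ the set $S\cap B(z,r)$ is covered by $C/\tau\le\tau^{-9/8}$ balls of radius $\tau r$ centered on $S$. Iterating and using (3.1), we get
$$\mu\big(B(x,r)\cap\{d\le s\}\big)\le Cr^2(s/r)^{7/8}.$$
Sum over the dyadic values of $d$. ∎

We also record a consequence of Fubini's theorem. For $x\in R$, every $y\in\Sigma\cap\frac12B_x$ satisfies $x\in B_y$. So for $\phi\ge0$ and $X\subset R$,
$$\int_X\phi\le C\int_{X'}\frac1{d(y)^2}\Big(\int_{B_y}\phi\Big)d\mu(y),\qquad X'=\Sigma\cap\bigcup_{x\in X}\tfrac12B_x.\tag{3.4}$$

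## 4. Weighted estimates of the second fundamental form

We start with estimates on a single Whitney ball.

**Lemma 4.1.** *Let $y\in R$.*

1. *There is a unit vector $e_y$ with $\|N-e_y\|_{L^8(4B_y)}\le Cd(y)^{1/4}\|A\|_{L^2(5B_y)}$.*
2. *For every unit vector $e$ and all $x,x'\in\Sigma\cap3B_y$,*
$$|(x-x')\cdot e|\le C|x-x'|^{3/4}\|N-e\|_{L^8(4B_y)}.$$
3. *For every affine function $\ell$ on $\mathbb R^3$ with $|\nabla\ell|\ge\frac12$,*
$$a(y)\le C\|H\|_{L^2(2B_y)}+\frac C{d(y)}\sup_{\Sigma\cap2B_y}|\ell|.$$

*Proof.* Scale so that $B_y$ has radius 1, and use the conformal chart $f$ of $10B_y$. Item (1) is the Sobolev–Poincaré inequality. Item (2) is Morrey's inequality, since $|\nabla^\Sigma(x\cdot e)|\le|N-e|$.

For (3), we may assume that $e=\nabla\ell$ is a unit vector. On $D_{3/2}$ write $f=f_0+f_1$, where $f_0$ is harmonic and $f_1$ vanishes on the boundary. By (2.3), $\|f_1\|_{W^{2,2}}\le C\|H\|_{L^2(2B_y)}$. Interior estimates give
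$$\|\nabla^2f_0\|_{C^0(D_{5/4})}\le C,\qquad\|\ell\circ f_0\|_{C^2(D_{5/4})}\le C\sup_{\Sigma\cap2B_y}|\ell|.$$
Write $N=(N\cdot e)e+N'$, and note that $|N'|=|\nabla^\Sigma\ell|$. From $A_{ij}=N\cdot\partial_{ij}f$ we obtain, on $D_{5/4}$,
$$|A|\le C\big(|\nabla^2f_1|+|\nabla^2(\ell\circ f_0)|+|\nabla(\ell\circ f)|\big).$$
The preceding bounds control the $L^2$ norm of each term. Since $f(D_{5/4})\supset\Sigma\cap B_y$, this proves (3). ∎

We shall use the following compactness fact twice. Near a regular point of the limit $Z$ of a blow-up sequence, the conformal charts $f_k$ converge in $W^{2,2}$ to an isometric chart of $Z$. Suppose that $e_k$ are unit vectors, that $u_k=x\cdot e_k/E_k$ is bounded there, and that $\|H_k\|_{L^2}=o(E_k)$ there. By (2.3), $\Delta(u_k\circ f_k)\to0$ in $L^2$. Hence
$$u_k\circ f_k\text{ subconverges in }W^{2,2}_{loc}\text{ to a harmonic function.}\tag{4.1}$$

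For $z\in S$, define
$$E(z,r)=\sup_{y\in R\cap B(z,r)}\Big(\frac{d(y)}r\Big)^{1/4}a(y),\qquad G(z,r)^2=\int_{B(z,r)}\Big(\frac dr\Big)^{1/2}|H|^2.$$
Both quantities are scale invariant. By (3.2), $E(z,r)\le\psi$.

**Lemma 4.2.** *There is a universal $M_0$ with the following property. Let $z\in S$, let $F$ be a face meeting $B(z,r)$, and put $E=E(z,M_0r)$. There is a unit vector $e$ such that*
$$|(x-x')\cdot e|\le CE\,r^{1/4}|x-x'|^{3/4}\qquad\text{for }x,x'\in\overline F\cap B(z,r),\tag{4.2}$$
$$\int_{F\cap B(z,r)\cap\{d\le s\}}|N-e|^2\le CE^2r^2(s/r)^{3/8}\qquad\text{for }0<s\le r.\tag{4.3}$$

*Proof.* We choose $M_0$ so that all chains below, together with their enlarged Whitney balls, lie in $B(z,M_0r)$. By Lemma 3.4(1), there is $y_*\in F\cap B(z,Cr)$ with $r\le d(y_*)\le Cr$. Put $e=e_{y_*}$.

By (3.2), $\|A\|_{L^2(5B_y)}\le CE(r/d(y))^{1/4}$. If $y'\in B_y$, the balls $4B_y$ and $4B_{y'}$ overlap in measure at least $cd(y)^2$. So Lemma 4.1(1) gives
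$$|e_y-e_{y'}|\le CE(r/d(y))^{1/4}.$$
Sum this along a chain from $y$ to $y_*$. By Lemma 3.4(2), the smallest scale dominates, so $|e_y-e|\le CE(r/d(y))^{1/4}$. Therefore
$$\|N-e\|_{L^8(4B_y)}\le CEr^{1/4}\qquad\text{for }y\in F\cap B(z,Cr).\tag{4.4}$$

If $x'\in B_x$, then (4.2) follows from (4.4) and Lemma 4.1(2). For other $x,x'\in F$, apply this case along a chain from $x$ to $x'$. Now the largest scale dominates, and $\sum_id(y_i)^{3/4}\le C|x-x'|^{3/4}$. The inequality extends to $\overline F$ by continuity.

Finally, (4.4) and Hölder's inequality give $\int_{B_y}|N-e|^2\le CE^2r^{1/2}d(y)^{3/2}$. Then (4.3) follows from (3.4) and (3.3). ∎

Put $M=4M_0$. The next proposition is the estimate across a triple edge.

**Proposition 4.3.** *There is a universal $C_0$ such that for every $\theta\in(0,\frac14)$ there are $\sigma\in(0,\theta)$ and $C_\theta$ with the following property, when $\varepsilon$ is small depending on $\theta$. Let $y\in R$ satisfy $d(y)\le\sigma|y|$. Let $z$ be a nearest point of $S$ to $y$, and put $r=d(y)/\theta$. Then*
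$$a(y)\le C_0\theta\,E(z,Mr)+C_\theta\,G(z,Mr).$$

*Proof.* Fix $\theta$. Suppose the inequality fails with $\sigma_k\to0$, $\varepsilon_k\to0$ and $C_\theta=k$, where $C_0$ is chosen at the end. Rescale so that $z_k=0$ and $r_k=1$, and drop the tildes.

By Lemma 3.1, the limit is a rotation of $\mathbb Y$, and we take its spine to be the $x_3$-axis. Put $E_k=E(0,M)$, so that $E_k\to0$. Since $a(y_k)\le(M/\theta)^{1/4}E_k$, we have $E_k>0$ and $G(0,M)=o(E_k)$. By Cauchy–Schwarz and Lemma 3.5,
$$\int_{B_3}|H_k|\le CG(0,M)=o(E_k).\tag{4.5}$$
On compact subsets of $B_4$ away from the axis, we also have $\|H_k\|_{L^2}=o(E_k)$.

*Step 1: the limit functions.* Let $P_1,P_2,P_3$ be the limit half-planes. Let $\nu_i$ be the unit vector in $P_i$ orthogonal to the axis and pointing into $P_i$, and put $n_i=e_3\times\nu_i$.

By Lemmas 3.2 and 3.3, exactly three faces $F_i^k$ meet $B_4$, and they converge to the $P_i$. Each closure $\overline{F_i^k}$ contains $S_k\cap B_4$. Lemma 4.2 in $B_4$ gives a unit vector $n_i^k$ for each face.

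Choose $\zeta_k\in S_k$ with $\zeta_k\to e_3$. After rotations tending to the identity, $\zeta_k$ lies on the axis. By (4.2), $|\zeta_k\cdot n_i^k|\le CE_k$. So, changing $n_i^k$ by at most $CE_k$, we may assume $n_i^k\perp e_3$ while keeping (4.2) and (4.3). By (4.2), $n_i^k\to\pm n_i$, and we orient the faces so that the sign is $+$.

The functions $u_i^k=x\cdot n_i^k/E_k$ are uniformly bounded and uniformly Hölder on $\overline{F_i^k}\cap B_4$. So they converge uniformly to functions $u_i$ on $\overline{P_i}\cap B_4$, meaning that $u_i^k(x_k)\to u_i(x)$ whenever $x_k\to x$.

Use the coordinates $(\varrho,x_3)$, with $\varrho=(x_1^2+x_2^2)^{1/2}$, on each $P_i$. We regard all $u_i$ as functions on
$$Q=\{\varrho\ge0,\ \varrho^2+x_3^2<9\}.$$
They are continuous, $|u_i|\le C$, and by (4.1) they are harmonic in the interior. By (4.3), they lie in $W^{1,2}(Q)$.

For smooth $\phi$ supported in $B_3$,
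$$\int_{F_i^k}\nabla^\Sigma u_i^k\cdot\nabla^\Sigma\phi\longrightarrow\int_{P_i}\nabla u_i\cdot\nabla^{P_i}\phi.\tag{4.6}$$
Away from the axis this follows from (4.1). The contribution of $\{d\le s\}$ tends to zero with $s$, uniformly in $k$, by (4.3).

*Step 2: the Dirichlet condition.* The vectors $n_i^k$ lie in one plane, and $\sum n_i=0$. So there are numbers $b_i^k\to1$ with $\sum_ib_i^kn_i^k=0$. Thus $\sum_ib_i^ku_i^k=0$ on $S_k\cap B_4$. Since $S_k$ converges to the axis,
$$u_1+u_2+u_3=0\qquad\text{on }\{\varrho=0\}.\tag{4.7}$$

*Step 3: the Neumann condition.* Let $\phi=\varphi(\varrho,x_3)$, where $\varphi\in C_c^\infty(Q)$ and $\partial_\varrho\varphi=0$ near $\{\varrho=0\}$. Testing (1.1) with constant vectors times $\phi$ and using (4.5), we get
$$\int\nabla^\Sigma\phi=o(E_k).$$
Put $\nu_i^k=n_i^k\times e_3$. Take the component orthogonal to $e_3$, and recall that $\mu(S_k\cap B_3)=0$. This gives
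$$\sum_in_i^k\int_{F_i^k}n_i^k\cdot\nabla^\Sigma\phi+\sum_i\nu_i^k\int_{F_i^k}\nu_i^k\cdot\nabla^\Sigma\phi=o(E_k).\tag{4.8}$$
In the first sum, $n_i^k\cdot\nabla^\Sigma\phi=E_k\nabla^\Sigma u_i^k\cdot\nabla^\Sigma\phi$. In the second,
$$\nu_i^k\cdot\nabla^\Sigma\phi=(N\times e_3)\cdot\nabla\phi+\det(n_i^k-N,\,e_3,\,\nabla^\Sigma\phi).$$

The vector $\nabla^\Sigma\phi$ is tangent to $\Sigma_k$. The normal component of $n_i^k-N$ has length $\frac12|N-n_i^k|^2$, and that of $e_3$ has length at most $|N-n_i^k|$. So the determinant is bounded by $C|\nabla\phi|\,|N-n_i^k|^2$. By (4.3), its integral is $O(E_k^2)$.

The other term equals $\partial_\varrho\varphi\cdot J$, where $J=N\cdot(e_3\times\nabla\varrho)$ is the oriented Jacobian of the map $(x_3,\varrho)$ on $F_i^k$. Choose $s>0$ such that $\partial_\varrho\varphi$ is supported in $Q\cap\{\varrho>s\}$. For large $k$, the map is proper over this connected set, because $S_k\cap B_4\subset\{\varrho<s/2\}$. So it has a constant integer degree there.

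The faces converge to $P_i$ as measures, and $J\to1$ in $L^1$ away from the axis. The degree is therefore 1 for large $k$, and
$$\int_{F_i^k}(N\times e_3)\cdot\nabla\phi=\int_Q\partial_\varrho\varphi=-\int\varphi(0,x_3)\,dx_3.$$

Put $c_k=E_k^{-1}\sum_i\nu_i^k$. Dividing (4.8) by $E_k$ gives
$$\sum_in_i^k\int_{F_i^k}\nabla^\Sigma u_i^k\cdot\nabla^\Sigma\phi=c_k\int\varphi(0,x_3)\,dx_3+o(1).$$
One fixed choice of $\varphi$, together with (4.3), shows that $|c_k|\le C$ for large $k$. Let $c_k\to c_\infty$, and put $W=\sum_iu_in_i$. By (4.6),
$$\int_Q\nabla(W+c_\infty\varrho)\cdot\nabla\varphi=0.$$
The admissible $\varphi$ are dense in $C_c^\infty(Q)$ for the $W^{1,2}$ norm. So $W+c_\infty\varrho$ extends harmonically by even reflection.

*Step 4: conclusion.* By (4.7), $u_1+u_2+u_3$ extends harmonically by odd reflection. Since
$$u_i=\tfrac13(u_1+u_2+u_3)+\tfrac23W\cdot n_i,$$
we obtain $|\nabla^2u_i|\le C$ on $Q\cap D_1$.

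The points $y_k$ converge to a point $y$ in some $P_i$, with $|y|=\theta$. Let $\lambda$ be the first order Taylor polynomial of $u_i$ at $y$, extended to an affine function on $\mathbb R^3$. Put $\ell_k=x\cdot n_i^k-E_k\lambda$. Then $|\nabla\ell_k|\to1$, and
$$|\ell_k|\le(C\theta^2+o(1))E_k\qquad\text{on }\Sigma_k\cap2B_{y_k}.$$
Lemma 4.1(3) gives $a(y_k)\le C\theta E_k+o(E_k)$, with $C$ universal. Taking $C_0=2C$ yields a contradiction. ∎

For the remaining Whitney balls we use the function $g$ from (2.2).

**Proposition 4.4.** *For all $\sigma,\delta>0$ there is $C_{\sigma,\delta}$ such that, for small $\varepsilon$ and all $y\in R$ with $d(y)\ge\sigma|y|$,*
$$a(y)\le\delta\|A\|_{L^2(5B_y)}+C_{\sigma,\delta}\|g\|_{L^2(5B_y)}.$$

*Proof.* Suppose this fails with $\varepsilon_k\to0$ and $C_{\sigma,\delta}=k$. Rescale about the origin so that $d(y_k)=1$. Then $1\le|y_k|\le1/\sigma$, and the limit $Z$ is a cone with vertex $0$.

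Put $E_k=\|A\|_{L^2(5B_{y_k})}$. Then $0<E_k\to0$ and $\|g\|_{L^2(5B_{y_k})}=o(E_k)$. With $e=e_{y_k}$ and $u_k=x\cdot e/E_k$, decomposing $e$ into normal and tangential parts gives
$$u_k-x\cdot\nabla^\Sigma u_k=E_k^{-1}(x\cdot N)(N\cdot e).$$
The right side tends to zero in $L^2(4B_{y_k})$. By this identity and Lemma 4.1(1)–(2), $u_k$ is bounded on $\Sigma_k\cap3B_{y_k}$, uniformly in $k$.

By (4.1), $u_k$ converges to a harmonic function $u$ on a flat disk in $Z$, and $u=x\cdot\nabla u$. Differentiating gives $\nabla^2u(x,\cdot)=0$. Here $x\ne0$ and $\nabla^2u$ is trace free, so $\nabla^2u=0$.

Extend $u$ to an affine function on $\mathbb R^3$, and apply Lemma 4.1(3) to $x\cdot e-E_ku$. This gives $a(y_k)=o(E_k)$, contradicting $a(y_k)>\delta E_k$. ∎

We now combine the two propositions in one weighted estimate.

**Theorem 4.5.** *For $y_0\in R\cap B_2$,*
$$a(y_0)^2\le C\int_{B_4}\frac{d(x)^{1/2}\,d(y_0)^{3/2}}{\big(|x-y_0|+d(x)+d(y_0)\big)^2}\,g(x)^2\,d\mu(x)+\psi\,d(y_0)^{3/2}.\tag{4.9}$$
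*Consequently, $\int_{B_1\setminus S}|A|^2\le\psi$.*

*Proof.* Put
$$\Gamma(y)=|y-y_0|+d(y)+d(y_0),\qquad\omega(y)=\frac{d(y)^{1/4}d(y_0)^{3/4}}{\Gamma(y)},\qquad\mathcal M=\sup_{R\cap B_4}\omega a.$$
Since $\omega\le1$ and $a\le\psi$, the number $\mathcal M$ is finite. Let $\theta$ be small, and take $\sigma$ from Proposition 4.3. Decreasing $\sigma$, we may assume $3\sigma(1+M/\theta)<1$. We bound $\omega(y)a(y)$ for $y\in R\cap B_4$ in three cases.

*Case 1: $|y|\ge3$.* Then $\Gamma(y)\ge1$, so $\omega(y)a(y)\le\psi\,d(y_0)^{3/4}$.

*Case 2: $|y|<3$ and $d(y)\le\sigma|y|$.* Take $z$ and $r$ as in Proposition 4.3. Then $B(z,Mr)\subset B_4$. For $x$ in this ball,
$$\Gamma(x)\le\Gamma(y)+Cr\le C\Gamma(y)/\theta.$$
Since $d(y)=\theta r$, it follows that
$$\omega(y)\Big(\frac{d(x)}{Mr}\Big)^{1/4}\le C\theta^{-3/4}\omega(x).$$
Proposition 4.3 therefore gives
$$\omega(y)a(y)\le C\theta^{1/4}\mathcal M+C'_\theta\|\omega g\|_{L^2(B_4)}.$$

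*Case 3: $|y|<3$ and $d(y)>\sigma|y|$.* On $5B_y\subset B_4$, the weight $\omega$ is comparable to $\omega(y)$. By Proposition 4.4 and (3.2),
$$\omega(y)a(y)\le C\delta\mathcal M+C'_{\sigma,\delta}\|\omega g\|_{L^2(B_4)}.$$

Fix $\theta$ and $\delta$ so that both coefficients of $\mathcal M$ are at most $\frac12$. Absorbing these terms gives
$$\mathcal M\le C\|\omega g\|_{L^2(B_4)}+\psi\,d(y_0)^{3/4}.$$
As $\omega(y_0)=\frac12$, this proves (4.9).

Multiply (4.9) by $d(y_0)^{-2}$ and integrate over $y_0\in R\cap B_2$. For fixed $x\in R\cap B_4$, Lemma 3.5 on the balls $B(x,2^jd(x))$ gives
$$d(x)^{1/2}\int_{B_2}\frac{d(y_0)^{-1/2}}{(|x-y_0|+d(x))^2}\,d\mu(y_0)\le C\sum_{j\ge0}2^{-j/2}\le C.$$
The same lemma gives $\int_{B_2}d^{-1/2}\le C$. By (3.4) and (2.2),
$$\int_{B_1\setminus S}|A|^2\le C\int_{B_4}g^2+\psi\le\psi.\qquad∎$$

By scaling, $\int_{B_\rho\setminus S}|A|^2\le\psi$ for every fixed $\rho$.

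## 5. Lipschitz estimates

We parameterize the edges, then flatten each face, and finally match the two constructions. Three classical results are needed.

**(a)** ([DT12, Theorem 1.13], extending [To95].) Let $X\subset\mathbb R^3$ be closed, with $0\in X$. For $x\in X\cap B_{10}$ and $r\le10$, suppose $X$ is $\tau$-close in $B(x,r)$ to a line through $x$, where $\tau$ is small and universal. Put
$$\beta(x,r)=\frac1r\inf_l\sup_{X\cap B(x,r)}\operatorname{dist}(\cdot,l),$$
the infimum being over lines $l$ through $x$. If $\sum_{j\ge0}\beta(x,10^{-j})^2\le J$ on $X\cap B_{10}$, then $X\cap B_1$ lies in a $C(J)$-bi-Lipschitz image of a line.

**(b)** ([Hé02, Lemma 5.1.4], [We69].) Let $N\in W^{1,2}(D_1,S^2)$ have small energy. Then $N^\perp$ has a positive orthonormal frame whose energy is at most $C\int|\nabla N|^2$. Consequently, by Wente's inequality, the equation $-\Delta v=N\cdot(\partial_1N\times\partial_2N)$ has a solution $v\in W_0^{1,2}(D_1)$ with $\|v\|_{L^\infty}\le C\int|\nabla N|^2$.

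**(c)** ([Tu81], [Ma95].) A bi-Lipschitz embedding of an interval of $\mathbb R$ into $\mathbb C$ extends to a bi-Lipschitz homeomorphism of $\mathbb C$. The new constant depends only on the original one.

Let $\gamma$ map each ray of $\operatorname{sing}\mathbf C$ to the corresponding edge of $\Sigma$ by arc length, starting at $0$. The next proposition includes the assertion that this is possible.

**Proposition 5.1.** *The edges are rectifiable, and $\gamma$ is $C$-bi-Lipschitz on $\operatorname{sing}\mathbf C\cap\overline B_\rho$ for every fixed $\rho$ and small $\varepsilon$.*

*Proof.* Let $z\in S$ and $r\le c|z|$, with $c$ small. By Lemmas 3.1–3.3, $\Sigma$ is close to a copy of $\mathbb Y$ in $B(z,r)$, and $S$ is close to its spine.

Apply Lemma 4.2 to two of the three faces at $z$. Since $E(z,M_0r)\le\psi$, the resulting vectors $e,e'$ are close to normals of two half-planes of this cone. So they span a plane with a uniformly nondegenerate angle. Both closed faces contain $S\cap B(z,r)$. Hence (4.2) gives, for the set $S$,
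$$\beta(z,r)^2\le CE(z,M_0r)^2\le C\int_{R\cap B(z,2M_0r)}\Big(\frac dr\Big)^{1/2}|A|^2.$$

Sum this over the radii $10^{-j}r$. A point $x$ contributes only to radii at least $d(x)/2M_0$, so its weights form a bounded geometric series. By Theorem 4.5,
$$\sum_{j\ge0}\beta(z,10^{-j}r)^2\le\psi.$$

After decreasing $c$, (a) yields $\mathcal H^1(S\cap B(z,r))\le Cr$ for $r\le c|z|$. Each dyadic annulus about $0$ meets $S$ in a set covered by boundedly many such balls. Summing over annuli, we obtain the same bound for all $z$ and $r$.

By Lemma 3.4(3), any $z,z'\in S$ are now joined in $S$ by an arc of length at most $C|z-z'|$. The union of the edges is a tree, so this is the unique arc joining them. Its length is comparable to $|\gamma^{-1}z-\gamma^{-1}z'|$. ∎

**Proposition 5.2.** *Fix $\rho$, and let $\varepsilon$ be small. For every face $F$ there is a map $\Phi:\overline F\cap B_\rho\to\mathbb C$ with $\Phi(0)=0$ and*
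$$\tfrac12|x-x'|\le|\Phi(x)-\Phi(x')|\le2|x-x'|.$$

*Proof.* Write $F=h(K\cap B_\Lambda)$, and put $F'=h(K\cap B_{C\rho})$. Choose $C$ so that $F'$ contains the chains joining points of $F\cap B_{5\rho}$, together with the parts of $\Sigma$ in their doubled Whitney balls.

The oriented conformal charts make $F$ a Riemann surface. Indeed, their transition maps are bi-Lipschitz and conformal almost everywhere, hence holomorphic. Since $F'$ is a proper simply connected subdomain of the topological disk $F$, there is a conformal parameterization $f:D_1\to F'$. Write its metric as $e^{2w}|dz|^2$, and regard $N$ as a map on $D_1$.

By Theorem 4.5, $\int_{D_1}|\nabla N|^2\le\psi$. The Gauss equation for $W^{2,2}_{loc}$ conformal immersions reads
$$-\Delta w=N\cdot(\partial_1N\times\partial_2N);$$
see [Hé02] or [BZ22, Section 6]. By (b), there is $v$ with $|v|\le\psi$ such that $w-v$ is harmonic.

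Choose a holomorphic function $\Upsilon$ on $D_1$ with $|\Upsilon'|=e^{w-v}$, and put $\Phi=\Upsilon\circ f^{-1}$. Then $\Phi$ is conformal, with stretching factor between $1-\psi$ and $1+\psi$.

In a conformal chart we obtain $|\Phi(x)-\Phi(x')|\le2|x-x'|$ for $x'\in\Sigma\cap B_x$. Summing along chains shows that $\Phi$ is $C$-Lipschitz on $F\cap B_{5\rho}$.

Suppose the asserted inequalities fail at $x_k,x_k'\in F_k\cap B_\rho$, with $\varepsilon_k\to0$. Blow up at $x_k$ with radius $|x_k-x_k'|$, and rescale $\Phi_k-\Phi_k(x_k)$ by the same factor. By Lemma 3.3, the maps converge uniformly to a Lipschitz map on $\overline{K_\infty}\cap B_2$, where $K_\infty$ is a face of the limit model.

In conformal charts, the maps are holomorphic and the moduli of their derivatives tend to 1. The limit is therefore an isometry on the convex set $K_\infty\cap B_2$, and by continuity on $\overline{K_\infty}\cap B_2$. So
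$$\frac{|\Phi_k(x_k)-\Phi_k(x_k')|}{|x_k-x_k'|}\to1,$$
a contradiction. Finally, extend $\Phi$ to the closure and subtract $\Phi(0)$. ∎

*Proof of Theorem 1.1.* The curvature bound is Theorem 4.5. It remains to construct $\Psi$.

Let $K$ be a face of $\mathbf C$, and let $F$ be the corresponding face of $\Sigma$. Fix a norm-preserving bi-Lipschitz map $T$ from $\overline K$ onto the closed upper half-plane, obtained by rescaling the polar angle.

For $\rho_1<\rho$, Propositions 5.1 and 5.2 show that $\Phi\circ\gamma\circ T^{-1}$ is a $C$-bi-Lipschitz embedding of $[-\rho_1,\rho_1]$. Extend it by (c) to a map $\mathcal G$ of $\mathbb C$, and put $\Xi=\mathcal G^{-1}\circ\Phi$. This map is $L_1$-bi-Lipschitz on $\overline F\cap B_\rho$, with $L_1$ universal, and
$$\Xi(0)=0,\qquad\Xi\circ\gamma=T\quad\text{on }\partial K\cap\overline B_{\rho_1}.\tag{5.1}$$
Now fix $\rho_1\ge1$ so large that $\gamma(\operatorname{sing}\mathbf C\cap\overline B_{\rho_1})\supset S\cap\overline B_{2L_1}$, and take $\rho=\rho_1+2L_1+1$.

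We have $\Xi^{-1}(D_1)\subset B_{L_1}$. By (5.1), the part of $\partial F$ mapped into $D_1$ is mapped onto $(-1,1)$. By invariance of domain and compactness, the image of $F\cap B_\rho$ meets $D_1\setminus\mathbb R$ in a nonempty set that is both open and relatively closed. This set is one half-disk or both.

It cannot be both. Otherwise $\Xi^{-1}$ would embed $D_1$ into $\overline F$ and send the center to a boundary point of this surface with boundary. Reflecting $\Xi$ in the real axis if necessary, we may assume that the set is the upper half-disk.

Define $\Psi=\Xi^{-1}\circ T$ on $\overline K\cap B_1$. This map is $C$-bi-Lipschitz, it equals $\gamma$ on $\partial K\cap B_1$, and its image contains $\overline F\cap B_{1/L_1}$. The maps for the different faces therefore fit together, and items (1) and (3) hold.

The map $\Psi$ is $C$-Lipschitz, because any two points of $\mathbf C\cap B_1$ are joined in this set by a polygonal path of comparable length.

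For the lower bound, let $x=\Psi(\xi)\in\overline F$ and $x'=\Psi(\xi')\in\overline{F^*}$, where $F\ne F^*$ are faces. A Whitney ball meets only one face, so $d(x)+d(x')\le C|x-x'|$. Let $z\in\partial F$ and $z'\in\partial F^*$ be nearest to $x$ and $x'$. They lie in $B_{2L_1}$, since $0$ belongs to both boundaries. By Lemma 3.4(1),
$$|x-z|+|x'-z'|\le C|x-x'|.$$
Using (5.1) on the two faces and Proposition 5.1, we conclude that
$$|\xi-\xi'|\le|\xi-\gamma^{-1}z|+|\gamma^{-1}z-\gamma^{-1}z'|+|\gamma^{-1}z'-\xi'|\le C|x-x'|.$$
This proves item (2). ∎

## 6. Miscellaneous

*Proof of Corollary 1.2.* If $\Theta(x)=1$, apply Theorem 2.3 in a small ball. Suppose $1<\Theta(x)<2$. As $r\to0$, we have $\Theta(x,r)\to\Theta(x)$ and $\int_{B(x,r)}|H|^2\to0$. So a rescaling about $x$ satisfies (1.2), and Theorem 1.1 applies. ∎

*Proof of Corollary 1.3.* By [KS04, Appendix], $\Sigma$ is compact and the Li–Yau inequality $\Theta\le\frac1{16\pi}\int|H|^2$ holds everywhere. Hence $\Theta<2$. Cover $\Sigma$ by finitely many of the neighborhoods given by Theorems 1.1 and 2.3. ∎

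Both kinds of junction occur in Corollary 1.3, as the double and triple bubbles in [RS24] show.

Kim and Tonegawa [KT20] showed that the one-dimensional Brakke flows they construct consist of $W^{2,2}$ networks at almost every time. Our theorem gives a counterpart for surfaces.

**Corollary 6.1.** *Let $(\mu_t)_{t\ge0}$ be an integral Brakke flow of surfaces in $\mathbb R^3$ with*
$$\sup_{x,r}\int\frac1{4\pi r^2}\,e^{-|y-x|^2/4r^2}\,d\mu_0(y)<2.$$
*Then for almost every $t$, the conclusion of Corollary 1.2 holds at every point of $\operatorname{spt}\mu_t$.*

*Proof.* For almost every $t$, the varifold is integral and $H\in L^2_{loc}(\mu_t)$. By Huisken's monotonicity formula, the displayed supremum does not increase in time. Letting $r\to0$ shows that it bounds the density at every point. ∎

**Remark 6.2.** The bound $\Theta<2$ is sharp. In Brakke's example [Br78, Section 6.1], $H$ is bounded and infinitely many catenoidal necks accumulate at points of density 2. Near such a point the topology is infinite and $A\notin L^2$.

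**Remark 6.3.** Theorem 1.1 has no $C^1$ version. Near the origin, deform $\mathbb Y$ by rotating each point $x$ about the spine through the angle $\log\log(1/|x|)$. On the spine the differential of this map is a rotation, so the three conormals still add up to zero. The curvature of the faces is $O\big(1/(|x|\log(1/|x|))\big)$, which is square integrable. A cutoff at the origin then shows that (1.1) holds with $H\in L^2$. However, every rotation of $\mathbb Y$ about its spine is a tangent cone at $0$.
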